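\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\newenvironment{proof}{\trivlist\item[]\emph{Proof}:}{\hfill$\Box$\endtrivlist}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{{\cal C}}

\begin{document}

\title{\bf Inner Products in Sublinear Time and Almost Linear Space,\\
and Top-$K$ Document Retrieval with Several Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $m$ binary vectors of dimension $u$ can be stored in almost linear space so that the exact inner product of any two of them is computed polynomially faster than they can be read. For every $\eps>0$ there is a $\delta>0$ and a deterministic data structure with space and construction time $O((mu)^{1+\eps})$ and query time $\tO(u^{1-\delta})$. The same holds for the product of any fixed number of vectors. For $m$ much larger than $u$, the known solutions with such a query time, including the recent one of Alman and Vassilevska Williams, need space close to $m^2$.

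As a consequence, $D$ ranked documents of total length $N$ can be indexed in $O(N^{1+\eps})$ space so that the top $K$ documents satisfying any Boolean combination of a fixed number of patterns are found in $\tO(K^{\delta}D^{1-\delta})$ time after the patterns are read. Thus an almost linear index is polynomially faster than a scan of the documents, whatever the relation between $D$ and $N$. We obtain analogous bounds for color queries on several ranges and for color counting in the plane.
\end{abstract}

\section{Introduction}
This paper is about color queries that involve more than one range. An array $A$ of length $N$ contains $\sigma$ distinct colors, and the colors have priorities. A query specifies $k$ ranges and a Boolean condition, for instance that a color occurs in the first two ranges but not in the third. We must count the colors that satisfy the condition, or report the $K$ such colors of highest priority.

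The motivation comes from search engines. Karpinski and Nekrich~\cite{KN11} solved the top-$K$ problem for one range in $O(K)$ time, and so obtained an optimal time index for ranked retrieval with one pattern. However, most searches consist of several terms. Such a search can be answered by testing each of the $D$ documents in turn. Already for two patterns and $D\le\sqrt N$, no index of almost linear size was known, to our knowledge, to be polynomially faster than this scan in the worst case.

The obstacle is a basic one. Two patterns select two vectors in $\{0,1\}^D$, and we need their inner product. There is no room for a table of all pairs, and it seems that without the table we must read the vectors. We show that this is not necessary.

{\bf Previous and Related Work.}
Retrieval with one pattern is well understood. Muthukrishnan~\cite{M02} reduced document listing to color reporting. Ranked versions were solved in~\cite{HSV09,KN11}. Navarro and Nekrich achieved optimal time for general relevance measures~\cite{NN17} and nearly optimal time on top of a compressed suffix array~\cite{NN25}.

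Queries with two patterns were introduced by Ferragina et al.~\cite{FKMS03}, and queries with a forbidden pattern by Fischer et al.~\cite{F12}. With $\tO(N)$ space, $K$ documents can be reported in $\tO(\sqrt{NK})$ time~\cite{CP10,HSTV10}. Afshani and Nielsen~\cite{AN16} survey later improvements and prove lower bounds in the pointer machine and semigroup models. The classical trade-off for intersecting $k$ sets has query time $T$ and space $O(N+(N/T)^k)$~\cite{GKLP17}. For counting colors in a rectangle, query time $\tO(T)$ is achieved with space $\tO(N+(N/T)^2)$~\cite{KRSV08,GH21}. In almost linear space, none of these bounds improves on a scan when the number of documents or colors is polynomially below $\sqrt N$. Set intersection over a small universe was studied by Goldstein, Lewenstein and Porat~\cite{GLP19}.

The closest result to ours is due to Alman and Vassilevska Williams~\cite{AV26}. It is the data structure version of the algorithm behind their refutation of the 3SUM and APSP hypotheses. For $m$ vectors of dimension $u\le m^{1/18}$, it returns inner products in $O(u^{0.437})$ time after $O(m^2/u^{0.063})$ preprocessing. More generally, for $u\le m^{0.12}$ and each $\tau>0$, query time $O(u^\tau)$ is obtained with preprocessing $O(m^2/u^{\gamma})$ for some $\gamma>0$. See~\cite{KL26,Ma26} for a simplified proof of the algorithm and a wider range of $u$. In these results the saving over the full table is a power of $u$. For example, the bound is $m^{2-o(1)}$ when $u=m^{o(1)}$.

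{\bf Our Results.}
Our main result concerns the following problem.
\begin{problem}[$k$-Product Problem]
Store matrices $M_1,\ldots,M_k\in\{0,1\}^{m\times u}$ so that for any rows $i_1,\ldots,i_k$ we can return the integer $\sum_{c=1}^u M_1[i_1,c]\cdots M_k[i_k,c]$.
\end{problem}
For every fixed $k$ and $\eps>0$ we solve it in $\tO(u^{1-\delta})$ time, where $\delta=\delta(k,\eps)>0$, with space and construction time $O((mu)^{1+\eps})$ (Theorem~\ref{thm:main}). There is no restriction on $m$ and $u$. Our saving in time is smaller than that of~\cite{AV26}, but the space drops from almost quadratic to almost linear, and it stays almost linear when there are $m^k$ possible queries.

\begin{problem}[Ranked Boolean Listing Problem]
Store $D$ ranked documents of total length $N$. A query consists of patterns $P_1,\ldots,P_k$, thresholds $t_1,\ldots,t_k$, a Boolean combination of the conditions ``$P_l$ occurs at least $t_l$ times'', and a number $K\ge1$. Return the $K$ highest ranked documents that satisfy it, in order of rank.
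\end{problem}
We solve this problem in $O(\sum_l|P_l|)+\tO(K^{\delta}D^{1-\delta})$ time with $O(N^{1+\eps})$ space. We can also count the matching documents exactly. Table~\ref{tbl} compares the bounds.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|c|c|}\hline
Problem & Source & Space & Query Time\\ \hline
inner products & scan & $O(mu)$ & $O(u)$\\
 & \cite{AV26}, $u\le m^{1/18}$ & $O(m^2/u^{0.063})$ & $O(u^{0.437})$\\
 & Theorem~\ref{thm:main} & $O((mu)^{1+\eps})$ & $\tO(u^{1-\delta})$\\ \hline
planar color counting & scan, \cite{KRSV08} & $\tO(N)$ & $\tO(\min(\sigma,\sqrt N))$\\
 & Theorem~\ref{thm:plane} & $O(N^{1+\eps})$ & $\tO(\sigma^{1-\delta})$\\ \hline
two patterns & scan, \cite{CP10,HSTV10} & $\tO(N)$ & $\tO(\min(D,\sqrt{NK}))$\\
$k$ patterns & Corollary~\ref{cor:doc} & $O(N^{1+\eps})$ & $\tO(K^\delta D^{1-\delta})$\\ \hline
\end{tabular}
\caption{Old and new bounds. The time to read the patterns is omitted.}
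\label{tbl}
\end{table}

{\bf Overview.}
The starting point is the identity
\[
x_1(i)y_1(j)+x_2(j)y_2(i)=\bigl(x_1(i)+x_2(j)\bigr)\bigl(y_1(j)+y_2(i)\bigr)-x_1(i)y_2(i)-x_2(j)y_1(j),
\]
which is in the spirit of Pan's trilinear aggregation~\cite{P84}. Two products are merged into one, and each correction term depends on a single index. The identity needs products that use the indices in different ways, whereas all terms of $\sum_c x_c(i)y_c(j)$ use them in the same way.

In section~\ref{sec:index} we remove this difficulty by restricting low-degree extensions to curves. This tool comes from instance hiding~\cite{BF90} and was used for a related purpose in multiparty communication~\cite{BGKL03}. In section~\ref{sec:round} we merge many products at once. Dividing an answer into a stored part and a part computed at query time is also the plan of~\cite{AV26}, which rests on a different identity. The new point is that our correction terms are instances of the same problem, in which the two factors share a larger part of their indices. In section~\ref{sec:main} we repeat the step a constant number of times, until the two factors have almost the same index and can be multiplied in advance. Sections~\ref{sec:color} and~\ref{sec:doc} contain the applications.

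We use the word RAM with words of logarithmic size and measure space in words. All constructions are deterministic. We write $[n]=\{1,\ldots,n\}$. The notation $\tO$ hides a power of the logarithm of the input size; this power may depend on $k$ and $\eps$.

\section{Changing the Indices of a Product}
\label{sec:index}
The construction has four parameters: a constant integer $e\ge10$, a constant positive multiple $a$ of $6$, a positive multiple $t$ of $e$, and a prime $p>\max(a,3e+3)$. We set
\[
\eta=\frac1e,\quad f=3e+3,\quad q=p^{f},\quad h=p^{3e},\quad n=\frac{p-1}2,\quad r=ant,\quad b=h^r,\quad s=\eta t .
\]
Note that $q^r=b^{1+\eta}$. In this section and the next, $\tO$ hides factors polynomial in $p$ and $t$. Both will be polylogarithmic in the input size.

Let $\F$ be the field with $q$ elements and fix $H\subset\F$ with $|H|=h$. Let $\Gamma_+$ and $\Gamma_-$ be the sets of nonzero squares and of non-squares of the prime field $\F_p$. Each has $n$ elements. A \emph{cell} is a pair $o=(i,j)$ with $i\in H^{[at]\times\Gamma_+}$ and $j\in H^{[at]\times\Gamma_-}$. Thus the cells form a $b\times b$ square.

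Given a cell $o$ and $l\in[at]$, let $\varphi_l$ be the polynomial of degree less than $p-1$ with $\varphi_l(x)=i_{l,x}$ for $x\in\Gamma_+$ and $\varphi_l(x)=j_{l,x}$ for $x\in\Gamma_-$. The elements of $Z=\F^{at}$ are called \emph{labels}. Each label $z$ defines two vectors in $\F^r$:
\[
\alpha_z(o)=\bigl(\varphi_l(z_l+x)\bigr)_{l\in[at],\,x\in\Gamma_+},\qquad
\beta_z(o)=\bigl(\varphi_l(z_l+x)\bigr)_{l\in[at],\,x\in\Gamma_-}.
\]
We have $\alpha_0(o)=i$ and $\beta_0(o)=j$. For other labels, we regard $\alpha_z(o)$ and $\beta_z(o)$ as alternative row and column indices of the cell. Our first lemma finds large classes of labels in which the row index of one label overlaps the column index of every other.

\begin{lemma}\label{lem:class}
For every integer $\kappa$ with $1\le\kappa\le a/4$, the set $Z$ can be partitioned into classes of size $p^{\kappa t}$ with the following property. If $z\ne z'$ are in the same class, then some $r/6$ coordinates of $\alpha_z(o)$ are equal, one by one, to some $r/6$ coordinates of $\beta_{z'}(o)$. The positions of these coordinates do not depend on $o$. The partition and the positions can be found in $\tO(b^2)$ time.
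\end{lemma}
\begin{proof}
We construct a linear code $\cC\subset\F_p^{at}$ of dimension $\kappa t$ and minimum distance at least $at/2$ by the greedy method. As long as the dimension is at most $at/4$, at most $p^{at/4}\,2^{at}\,p^{at/2}$ vectors are at distance less than $at/2$ from the code. This is less than $p^{at}$ because $p>16$. Adding any other vector to the basis preserves the bound on the distance. The classes are the cosets of $\cC$ in $Z$.

Let $z\ne z'$ be in one class. Then $d=z'_l-z_l$ is a nonzero element of $\F_p$ for at least $at/2$ values of $l$. Fix such an $l$. If $x\in\Gamma_+$ and $x-d\in\Gamma_-$, then coordinate $(l,x)$ of $\alpha_z(o)$ equals coordinate $(l,x-d)$ of $\beta_{z'}(o)$. Let $\chi$ be the quadratic character of $\F_p$. Since $\sum_x\chi(x)=0$ and $\sum_x\chi(x)\chi(x-d)=\sum_{x\ne0}\chi(1-d/x)=-1$, the number of such $x$ is
\[
\frac14\sum_{x\ne0,d}(1+\chi(x))(1-\chi(x-d))=\frac{p-1-\chi(d)+\chi(-d)}4\ge\frac{p-3}4\ge\frac n3 .
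\]
This gives at least $(at/2)(n/3)=r/6$ pairs of coordinates, and we keep exactly $r/6$. As $|Z|=q^{at}\le b$, exhaustive search takes $\tO(b^2)$ time.
\end{proof}

The second lemma rewrites a product in terms of the alternative indices. We write $[i=i']$ for $1$ if $i=i'$ and $0$ otherwise.

\begin{lemma}\label{lem:twist}
There is a set $\Omega$ with $|\Omega|\le p^{(f+1)t}$ and, for each $\omega\in\Omega$, a permutation $\pi_\omega$ of $Z$, a map $\xi_\omega$ from cells to $[b^{2\eta}]$, and integer valued functions $U_\omega$, $V_\omega$, such that
\begin{equation}\label{eq:twist}
[i=i']\,[j=j']\equiv\sum_{\omega\in\Omega}
U_\omega\bigl(i';\xi_\omega(o),\alpha_{\pi_\omega(z)}(o)\bigr)\,
V_\omega\bigl(j';\xi_\omega(o),\beta_{\pi_\omega(z)}(o)\bigr)\pmod{p^s}
\end{equation}
for all labels $z$ and all cells $o=(i,j)$ and $(i',j')$. All these maps can be evaluated in $\tO(1)$ time.
\end{lemma}
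\begin{proof}
Divide $[at]$ into $t$ groups of size $a$. A superscript $\tau$ denotes the part of a vector that belongs to group $\tau$. We first treat one group modulo $p$.

For $w\in H^{an}$, let $\ell_w$ be the polynomial in $an$ variables, of degree less than $h$ in each, that is $1$ at $w$ and $0$ elsewhere on $H^{an}$. Consider
\[
g(\theta)=\ell_{i'^\tau}\bigl(\alpha^\tau_{\theta z}(o)\bigr)\cdot\ell_{j'^\tau}\bigl(\beta^\tau_{\theta z}(o)\bigr).
\]
This is a polynomial in $\theta$ of degree less than $2an\cdot h\cdot p<ap^2h<q-1$. Every monomial of degree less than $q-1$ sums to zero over $\F$. Hence $g(0)=-\sum_{\theta\ne0}g(\theta)$. Moreover, $g(0)$ equals $E_\tau:=[i^\tau=i'^\tau]\,[j^\tau=j'^\tau]$.

Fix a basis $e_1,\ldots,e_f$ of $\F$ over $\F_p$ and an $\F_p$-linear map $\psi:\F\to\F_p$ with $\psi(1)=1$. If $x=\sum_\iota x_\iota e_\iota$, then $\psi(xy)=\sum_{\iota} x_\iota\,\psi(e_\iota y)$. We apply $\psi$ to the formula for $g(0)$ and represent elements of $\F_p$ by the integers $0,\ldots,p-1$. It follows that the integer
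\[
W_\tau:=-\sum_{\theta\in\F\setminus\{0\}}\ \sum_{\iota=1}^f
\Bigl(\ell_{i'^\tau}\bigl(\alpha^\tau_{\theta z}(o)\bigr)\Bigr)_{\iota}\cdot
\psi\Bigl(e_\iota\,\ell_{j'^\tau}\bigl(\beta^\tau_{\theta z}(o)\bigr)\Bigr)
\]
is congruent to $E_\tau$ modulo $p$.

Now we combine the groups. The left side of~(\ref{eq:twist}) is
\[
\prod_{\tau}E_\tau=\sum_{S\subseteq[t]}\ \prod_{\tau\in S}(E_\tau-W_\tau)\prod_{\tau\notin S}W_\tau .
\]
The terms with $|S|\ge s$ are divisible by $p^s$. Expanding the others gives
\[
\prod_\tau E_\tau\equiv\sum_{|S|<s}\gamma_S\prod_{\tau\in S}E_\tau\prod_{\tau\notin S}W_\tau\pmod{p^s},
\qquad \gamma_S=\sum_{d=0}^{s-1-|S|}(-1)^d\binom{t-|S|}{d}.
\]
Finally we expand each $W_\tau$. A resulting term $\omega$ is specified by $S$ and by a pair $(\theta_\tau,\iota_\tau)$ for each $\tau\notin S$. There are at most $(1+(q-1)f)^t\le p^{(f+1)t}$ terms.

Let $\pi_\omega$ multiply $z^\tau$ by $\theta_\tau$ for $\tau\notin S$ and leave the other groups unchanged. Let $\xi_\omega(o)$ encode $(i^\tau,j^\tau)_{\tau\in S}$; it takes at most $h^{2ans}=b^{2\eta}$ values. For arbitrary $\alpha,\beta\in\F^r$ put
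\begin{align*}
U_\omega(i';\xi,\alpha)&=(-1)^{t-|S|}\gamma_S\prod_{\tau\in S}[i^\tau=i'^\tau]\prod_{\tau\notin S}\bigl(\ell_{i'^\tau}(\alpha^\tau)\bigr)_{\iota_\tau},\\
V_\omega(j';\xi,\beta)&=\prod_{\tau\in S}[j^\tau=j'^\tau]\prod_{\tau\notin S}\psi\bigl(e_{\iota_\tau}\ell_{j'^\tau}(\beta^\tau)\bigr).
\end{align*}
Here $i^\tau$ and $j^\tau$ are read from $\xi$, and both functions are $0$ if $\xi$ is not a valid encoding. These definitions do not depend on $z$, and they give~(\ref{eq:twist}).
\end{proof}

\section{A Reduction in the Number of Products}
\label{sec:round}
We work modulo $p^s$ with a more general problem, in which the first two factors may share a part of their index. Let $k\ge2$. A \emph{$(\mu,\nu,u)$-instance} consists of residues $x_c(v,I)$ and $y_c(v,J)$, where $c\in[u]$, $v\in[\mu]$ and $I,J\in[\nu]$, together with $k-2$ binary matrices with $u$ columns. We call $v$ the \emph{shared} index and $I,J$ the \emph{private} indices.

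A query specifies $v,I,J$ and one row of each of the $k-2$ matrices. Let $w_c$ be the product of the entries of these rows in column $c$; for $k=2$ we have $w_c=1$. The answer to the query is
\[
\sum_{c=1}^u x_c(v,I)\,y_c(v,J)\,w_c \bmod p^s .
\]
Let $Q=|Z|$, $\lambda=p^{(f+1)t}$ and $R=p^{\kappa t}$, where $\kappa$ is as in Lemma~\ref{lem:class}. Suppose that $Q$ divides $u$ and that $\nu\ge b$.

{\bf Rewriting the Terms.}
We pad the private range with zeros to a multiple of $b$. Then we write $I=(I',i)$ and $J=(J',j)$, where $I',J'\in[\lceil\nu/b\rceil]$ and $o=(i,j)$ is a cell. We identify the columns with pairs in $[u/Q]\times Z$. For $\omega\in\Omega$, $d\in[u/Q]$ and $z\in Z$, let $c=c(\omega,d,z)$ be the column $(d,\pi_\omega^{-1}(z))$, and define
\begin{align*}
X_{\omega,d,z}(v,I',\xi,\alpha)&=\sum_{i'}U_\omega(i';\xi,\alpha)\,x_c(v,(I',i')),\\
Y_{\omega,d,z}(v,J',\xi,\beta)&=\sum_{j'}V_\omega(j';\xi,\beta)\,y_c(v,(J',j')).
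\end{align*}
Each of these values can be computed in $\tO(b)$ time. For a fixed query, we abbreviate
\[
\hat X_{\omega,d,z}=X_{\omega,d,z}(v,I',\xi_\omega(o),\alpha_z(o))\cdot w_{c(\omega,d,z)},\qquad
\hat Y_{\omega,d,z}=Y_{\omega,d,z}(v,J',\xi_\omega(o),\beta_z(o)).
\]
For each column $c$, take~(\ref{eq:twist}) with the label of $c$ and multiply it by $x_c(v,(I',i'))\,y_c(v,(J',j'))\,w_c$. Sum over $i'$, $j'$ and $c$. Since each $\pi_\omega$ is a permutation, the answer to the query is congruent to $\sum_{\omega,d,z}\hat X_{\omega,d,z}\hat Y_{\omega,d,z}$. With $C$ ranging over the classes of Lemma~\ref{lem:class}, this sum equals
\begin{equation}\label{eq:merge}
\sum_{\omega,d,C}\Bigl(\sum_{z\in C}\hat X_{\omega,d,z}\Bigr)\Bigl(\sum_{z\in C}\hat Y_{\omega,d,z}\Bigr)
-\sum_{\omega,C}\ \sum_{\substack{z,z'\in C\\ z\ne z'}}\Bigl(\sum_{d}\hat X_{\omega,d,z}\hat Y_{\omega,d,z'}\Bigr).
\end{equation}

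{\bf Merged Products.}
The first part of~(\ref{eq:merge}) has at most $\lambda\cdot(u/Q)\cdot(Q/R)=\lambda u/R$ terms. Fix one of them. Its second factor depends only on $(v,J',o)$. We store it in a table with $\mu\lceil\nu/b\rceil b^2\le2\mu\nu b$ entries.

Its first factor is the answer to a $(k-1)$-product query with $R$ columns, one for each $z\in C$. The first matrix of this product has rows $(v,I',o)$ and entries $X_{\omega,d,z}(v,I',\xi_\omega(o),\alpha_z(o))\bmod p^s$. The other matrices consist of the columns $c(\omega,d,z)$ of the $k-2$ given matrices.

{\bf Correction Terms.}
The second part of~(\ref{eq:merge}) has at most $\lambda QR$ terms, one for each triple $(\omega,z,z')$. Fix a triple. By Lemma~\ref{lem:class}, after a fixed reordering of coordinates we have $\alpha_z(o)=(\vartheta,\alpha')$ and $\beta_{z'}(o)=(\vartheta,\beta')$ with the same $\vartheta\in\F^{r/6}$. We regard
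\[
(v,\xi_\omega(o),\vartheta)\ \text{ as the shared index,}\qquad (I',\alpha')\text{ and }(J',\beta')\ \text{ as the private indices.}
\]
Then the sum over $d$ is the answer to a query on a new instance with $u/Q$ columns. Column $d$ of this instance consists of $X_{\omega,d,z}$, of $Y_{\omega,d,z'}$, and of column $c(\omega,d,z)$ of the other matrices. We call it a \emph{child} of the given instance. Its parameters are
\[
\mu'=\mu\, b^{2\eta}q^{r/6},\qquad \nu'=\lceil\nu/b\rceil\, q^{5r/6}.
\]
Recall that $q^r=b^{1+\eta}$. Since $\eta\le1/10$, we have $q^{5r/6}\le b^{11/12}$. We have proved the following.

\begin{lemma}\label{lem:round}
Let $Q$ divide $u$ and let $\nu\ge b$. A query on a $(\mu,\nu,u)$-instance reduces to
\begin{enumerate}
\item[(i)] at most $\lambda u/R$ merged products, each requiring one table look-up and one $(k-1)$-product query with $R$ columns, where the table and the first matrix have at most $2\mu\nu b$ rows; and
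\item[(ii)] one query on each of at most $\lambda QR$ children, which are $(\mu',\nu',u/Q)$-instances with
\[
\nu'\le2\nu\, b^{-1/12},\qquad \mu'\nu'\le2\mu\nu\, b^{3\eta}.
\]
\end{enumerate}
The reduction takes $\tO(1)$ time per merged product and per child. The tables, matrices and children do not depend on the query. Each entry of a matrix or of a child is computed in $\tO(b)$ time, and each entry of a table in $\tO(Rb)$ time.
\end{lemma}

\section{An Almost Linear Space Data Structure}
\label{sec:main}
{\bf Our Approach.}
In Lemma~\ref{lem:round} the private range shrinks by a fixed power of $b$, while the size $\mu\nu$ of a column grows by an arbitrarily small power of $b$. We take $b$ to be a small power of $m$. After a constant number of rounds the private indices are almost gone, and the first two factors can be replaced by their product. Every round increases the total number of columns. We compensate by using much larger classes in each round than in the previous one.

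We use induction on $k$. The claim is that for every $\eps>0$ there is a $\delta\in(0,1)$ such that the $k$-product problem can be solved with construction time and space $O((mu)^{1+\eps})$ and query time $\tO(u^{1-\delta})$. For $k=1$ we store the row sums and take $\delta=1/2$.

Let $k\ge2$. Fix $e\ge10$ and $\eta=1/e$, and let $\delta'$ be the constant that the claim provides for $k-1$ and $\eta$. We will achieve construction time and space $(mu)^{1+O(\eta)}$, with an absolute constant in the exponent. The claim then follows by taking $e$ large.

When we apply the induction hypothesis, the first matrix contains residues smaller than $u$. We split it into $O(\log u)$ binary matrices, one for each bit. We also pad all matrices to the same number of rows.

{\bf Parameters.}
Let $f=3e+3$, $L=104e$ and $g_0=0$. For $\rho=1,\ldots,L$ define
\[
\kappa_\rho=\lceil(g_{\rho-1}+f+2)/\delta'\rceil,\qquad g_\rho=g_{\rho-1}+f+1+\kappa_\rho .
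\]
Further, let
\[
a=12\kappa_L,\qquad G=g_L+afL,\qquad \Lambda=\lceil(G+1)/\min(\delta',\eta)\rceil .
\]
All these numbers are constants. We first assume that $m$ exceeds a sufficiently large constant and that
\begin{equation}\label{eq:range}
(\log m)^{2e\Lambda}\le u\le m^{\zeta},
\end{equation}
where the constant $\zeta\in(0,1)$ is chosen as follows. Put
\[
p_0=\frac{\Lambda\log m}{3e^2a\log u}\ \ge\ \frac{\Lambda}{3e^2a\zeta}.
\]
By the prime number theorem, if $\zeta$ is small enough then $p_0>\max(a,f)$ and the interval $[p_0,2p_0]$ contains at least $2e\Lambda$ primes. We select exactly $2e\Lambda$ of them and build a separate structure for each.

Let $p$ be a selected prime, and let $t$ be the largest multiple of $e$ with $p^t\le u^{1/\Lambda}$. Since $p\le\log^2m$, condition~(\ref{eq:range}) gives $t\ge e$. This fixes all parameters of section~\ref{sec:index}. Put $\Delta=p^t$. By the maximality of $t$,
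\begin{equation}\label{eq:delta}
u^{1/(2\Lambda)}<\Delta\le u^{1/\Lambda}.
\end{equation}
We have $b=\Delta^{3ean}$ and $p_0/4\le n\le p_0$. Hence
\begin{equation}\label{eq:b}
m^{\eta/8}\le b\le m^{\eta}.
\end{equation}
The modulus $p^s=\Delta^{\eta}$ exceeds $u^{1/(2e\Lambda)}$, so the product of all the moduli exceeds $u$. The answer to a query lies between $0$ and $u$, and we recover it from its residues by Chinese remaindering. It remains to describe the structure for one prime.

{\bf Data Structure.}
We have $\lambda=\Delta^{f+1}$ and $Q=\Delta^{af}$. As $Q^L\le\Delta^G\le u$, we can add zero columns so that their number $u_0\le2u$ is divisible by $Q^L$. The input is now a $(1,m,u_0)$-instance. We make it the root of a tree of instances.

All instances at depth $\rho$ have the same parameters $(\mu_\rho,\nu_\rho,u_0/Q^\rho)$. If $\nu_\rho\ge b$, we apply Lemma~\ref{lem:round} to each of them with class size $R_{\rho+1}=\Delta^{\kappa_{\rho+1}}$. We call this round $\rho+1$. For each merged product we store its table and, by induction, a structure for its $(k-1)$-product query.

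If $\nu_\rho<b$, the instances at depth $\rho$ are leaves. In a leaf we form a single matrix with rows $(v,I,J)$ and entries $x_c(v,I)\,y_c(v,J)\bmod p^s$. A query on the leaf is then a $(k-1)$-product query, and we again store a structure obtained by induction.

Since $m$ is large, $2b^{-1/12}\le b^{-1/13}$, and therefore $\nu_\rho\le m\,b^{-\rho/13}$. By~(\ref{eq:b}) we have $m\,b^{-L/13}\le1$, so there are at most $L$ rounds.

{\bf Space Usage.}
Let $\rho$ be a depth that occurs in the tree. Since $\nu_\rho\ge1$, we have $b^\rho\le m^{13}$. By Lemma~\ref{lem:round},
\[
\mu_\rho\nu_\rho\le2^\rho\, m\,b^{3\eta\rho}=O(m^{1+39\eta}).
\]
Hence all matrices and tables, including the leaf matrices with $\mu_\rho\nu_\rho^2\le\mu_\rho\nu_\rho b$ rows, have $O(m^{1+40\eta})$ rows.

Round $\rho$ multiplies the number of instances by at most $\lambda QR_\rho=\Delta^{g_\rho-g_{\rho-1}}Q$. So there are at most $\Delta^{g_\rho}Q^\rho\le\Delta^G$ instances at depth $\rho$, and they have at most $u_0\Delta^{g_\rho}$ columns in total. The merged products of round $\rho$ have at most $\lambda u_0\Delta^{g_{\rho-1}}\le u_0\Delta^{g_\rho}$ columns in total. Since $\Delta^G\le u^\eta$, all matrices and tables together have $O(m^{1+40\eta}u^{1+\eta})$ entries.

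Computing these entries costs an additional factor $\tO(b)=\tO(m^\eta)$. The structures obtained by induction need $\tO\bigl((m^{1+40\eta}u^{1+\eta})^{1+\eta}\bigr)$ time and space altogether. The field $\F$ is constructed in $q^{O(1)}=\tO(1)$ time, and the classes in $\tO(b^2)$ time. Thus the construction time and the space are $(mu)^{1+O(\eta)}$.

{\bf Answering Queries.}
A query visits the whole tree and evaluates~(\ref{eq:merge}) at each internal node. Round $\rho$ has at most $\lambda u_0\Delta^{g_{\rho-1}}/R_\rho$ merged products, and each takes $\tO(R_\rho^{1-\delta'})$ time. By the choice of $\kappa_\rho$, their total cost is
\[
\tO\bigl(u\,\Delta^{g_{\rho-1}+f+1-\delta'\kappa_\rho}\bigr)=\tO(u/\Delta).
\]
The tree has $O(\Delta^G)$ nodes. Passing the query to a node takes $\tO(1)$ time, and answering it at a leaf takes $\tO(u^{1-\delta'})$ time. By the choice of $\Lambda$ we have $\Delta^{G+1}\le u^{\delta'}$, so this work is also $\tO(u/\Delta)$. By~(\ref{eq:delta}), the query time is $\tO(u^{1-1/(2\Lambda)})$.

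{\bf Arbitrary $m$ and $u$.}
We add zero rows, if necessary, so that $m\ge u^\eta$. This keeps the size within $O((mu)^{1+\eta})$. If $m$ is now bounded by a constant, then so is $u$. If $u<(\log m)^{2e\Lambda}$, a scan takes $\tO(1)$ time.

If $u>m^\zeta$, we divide the columns into groups of $u'=\lfloor m^\zeta\rfloor$, padding the last group. Each group satisfies~(\ref{eq:range}). We build a structure for each group and add up their answers. The construction time is still $(mu)^{1+O(\eta)}$. The query time is $\tO(u/(u')^{1/(2\Lambda)})$, and $u'=\Omega(u^{\eta\zeta})$. So $\delta=\eta\zeta/(2\Lambda)$ works in all cases, and the induction is complete.

\begin{theorem}\label{thm:main}
For every integer $k\ge1$ and every $\eps>0$ there is a $\delta>0$ with the following property. For any $k$ binary matrices with $m$ rows and $u$ columns, a data structure of size $O((mu)^{1+\eps})$ that answers $k$-product queries in $\tO(u^{1-\delta})$ time can be constructed deterministically in $O((mu)^{1+\eps})$ time.
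\end{theorem}

Integer entries can be split by sign and into bits. Also, $\|x-y\|^2=\|x\|^2+\|y\|^2-2\langle x,y\rangle$, and the squared norms can be stored. This gives the following consequence.

\begin{corollary}
For every $\eps>0$ there is a $\delta>0$ such that any $m$ vectors of dimension $u$ with $O(\log(mu))$-bit integer coordinates can be preprocessed in $O((mu)^{1+\eps})$ time, so that the exact inner product and the exact squared Euclidean distance of any two of them are computed in $\tO(u^{1-\delta})$ time.
\end{corollary}

\section{Color Queries on Several Ranges}
\label{sec:color}
From now on $k$ and $\eps\in(0,1)$ are arbitrary constants, and $\delta\in(0,1)$ is a constant that depends on them. Every space bound also bounds the construction time. Polylogarithmic factors in these bounds are absorbed by starting with a smaller $\eps$.

{\bf Intersections of Sets.}
Consider a family of sets of total size $N$ whose union has $\sigma\le N$ elements. As in~\cite{CP10}, we treat small and large sets separately. A set is \emph{large} if it has more than $\sigma^{1-\eps/3}$ elements. The incidence matrix of the large sets has at most $N\sigma^{\eps/3}\le N^{1+\eps/3}$ entries. We store $k$ copies of it in the structure of Theorem~\ref{thm:main} with exponent $\eps/3$. Every set is also stored as a sorted list.

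If $k$ query sets are all large, one product query gives the size of their intersection. Otherwise we take a set that is not large and search for each of its elements in the other sets. To intersect fewer than $k$ sets, we repeat one of them.

\begin{lemma}\label{lem:sets}
A family of subsets of $[\sigma]$ of total size $N$ can be stored in $O(N^{1+\eps})$ space so that the size of the intersection of at most $k$ of its sets is found in $\tO(\sigma^{1-\delta})$ time.
\end{lemma}

{\bf Counting.}
We use the reduction of~\cite{GJS95}. Position $x$ of the array $A$ is represented by the point $(x,x')$, where $x'$ is the previous position with the same color, or $0$ if there is none. Each color of $A[x_1..x_2]$ has exactly one point in $[x_1,x_2]\times[0,x_1-1]$. A range tree~\cite{B80} divides the points of this rectangle into $O(\log^2N)$ disjoint subsets from a fixed family of total size $\tO(N)$. We call the color sets of the members of this family \emph{canonical}. The only property we need is the following.

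\begin{quote}
$(*)$ The canonical sets have total size $\tO(N)$. The set of colors in any range is a disjoint union of $\tO(1)$ canonical sets, which can be identified in $\tO(1)$ time.
\end{quote}

A Boolean function of $k$ variables is a multilinear polynomial with integer coefficients. By $(*)$, the indicator of ``color $c$ occurs in the $l$-th range'' is a sum of $\tO(1)$ indicators of canonical sets. We substitute these sums into the polynomial, expand, and sum over all colors. The constant term contributes a multiple of $\sigma$. Each of the other $\tO(1)$ terms is a multiple of the size of an intersection of at most $k$ canonical sets. So Lemma~\ref{lem:sets} counts the qualifying colors in $\tO(\sigma^{1-\delta})$ time.

{\bf Reporting.}
As in~\cite{KN11}, we build a balanced binary tree on the colors in order of priority and use counting to guide the search. Let $C_v$ be the set of colors below a node $v$. At $v$ we store the structure of Lemma~\ref{lem:sets} for the nonempty intersections of the canonical sets with $C_v$, and a sorted list that locates the intersection for a given canonical set. On each level these families have total size $\tO(N)$. At $v$ we can count the qualifying colors of $C_v$ in $\tO(|C_v|^{1-\delta})$ time.

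We traverse the tree depth first, taking the child with higher priorities first and entering only nodes with a positive count. We stop after $K$ leaves or when the traversal ends. Every node that we enter is an ancestor of a reported leaf. So at depth $d$ we make at most $\min(2^d,2K)$ counting queries, at a total cost of
\[
\min(2^d,2K)\cdot\tO\bigl((\sigma/2^d)^{1-\delta}\bigr)=\tO(K^\delta\sigma^{1-\delta}).
\]
There are $O(\log\sigma)$ levels. The traversal does not need to know $K$ in advance.

\begin{theorem}\label{thm:color}
An array of length $N$ with $\sigma$ colors can be stored in $O(N^{1+\eps})$ space so that, for any Boolean condition on $k$ ranges, the colors that satisfy it are counted in $\tO(\sigma^{1-\delta})$ time, and the top $K$ of them are reported in order of priority in $\tO(K^\delta\sigma^{1-\delta})$ time.
\end{theorem}

{\bf Points in the Plane.}
Now consider $N$ colored points. After reduction to rank space, their coordinates are distinct. We first show that $(*)$ holds for quadrants $(-\infty,x]\times(-\infty,y]$; the other orientations are symmetric.

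For each color, let $(x_1,y_1),\ldots,(x_d,y_d)$ be its minimal points in order of increasing first coordinate, and let $x_{d+1}=\infty$. The color occurs in the quadrant if and only if some $l$ satisfies $x_l\le x<x_{l+1}$ and $y_l\le y$. There is at most one such $l$. Hence a three-dimensional range tree on the triples $(x_l,x_{l+1},y_l)$ provides the canonical sets.

To handle rectangles, we build a balanced tree on each coordinate. A pair of nodes, one from each tree, determines a subset of the points. These subsets have total size $O(N\log^2N)$, and we form the canonical sets for the quadrants of each nonempty subset. We split each side of a query rectangle at the lowest common ancestor of its endpoints. Then the points of the rectangle are the union of at most four quadrants of such subsets. A color occurs in the rectangle if and only if it occurs in one of the four, so our counting method applies with $k=4$.

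\begin{theorem}\label{thm:plane}
A set of $N$ points in the plane with $\sigma$ colors can be stored in $O(N^{1+\eps})$ space so that the distinct colors in any axis-parallel rectangle are counted exactly in $\tO(\sigma^{1-\delta})$ time.
\end{theorem}

\section{Document Retrieval}
\label{sec:doc}
{\bf Preliminaries.}
We use the generalized suffix tree of the documents. In $O(|P|)$ time it yields the locus of a pattern $P$, the node whose leaves are the occurrences of $P$. The following arrays are essentially those of~\cite{M02}.

For $t\ge1$, mark a node with a document $d$ if the node has at least $t$ leaves from $d$ and none of its children does. Let $A^t$ list all marks in preorder of their nodes. The nodes marked with $d$ have disjoint subtrees, so $A^t$ has $O(N/t)$ entries. A document contains $P$ at least $t$ times if and only if it has a mark in the subtree of the locus. These marks form a range of $A^t$, which we find by binary search. A pattern without a locus has an empty range.

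All arrays are built in $\tO(N)$ time. Indeed, in the compacted tree spanned by the leaves of $d$, a node with $n_1$ leaves whose largest child has $n_2$ leaves is marked exactly for $n_2<t\le n_1$. For a leaf we take $n_2=0$.

{\bf Ranked Boolean Listing.}
We concatenate all $A^t$ into an array of length $O(N\log N)$. Its colors are the documents and its priorities are their ranks. Each condition of a query becomes a range, and Theorem~\ref{thm:color} applies with $\sigma=D$.

\begin{corollary}\label{cor:doc}
There is an index of size $O(N^{1+\eps})$ that answers ranked Boolean listing queries with $k$ patterns in $O(\sum_l|P_l|)+\tO(K^\delta D^{1-\delta})$ time. It counts the matching documents in $O(\sum_l|P_l|)+\tO(D^{1-\delta})$ time.
\end{corollary}

{\bf Most Relevant Documents.}
Suppose that the score of a document is the sum of the frequencies of $P_1,\ldots,P_k$ in it. Fix a constant $\gamma>0$ and round each nonzero frequency down to a power of $1+\gamma$. There are $O(\log^kN)$ possible tuples of rounded frequencies. The documents with a given tuple are described by at most $2k$ threshold conditions. We go through the tuples in decreasing order of their sums, and list their documents with Corollary~\ref{cor:doc} until $K$ have been reported. The loci are computed only once.

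\begin{corollary}
For every constant $\gamma>0$, an index of size $O(N^{1+\eps})$ reports $K\le D$ documents in $O(\sum_l|P_l|)+\tO(K^\delta D^{1-\delta})$ time, such that the score of any unreported document is at most $1+\gamma$ times the score of any reported one.
\end{corollary}

\section{Conclusions}
Almost linear space suffices to compute exact inner products, and to answer ranked queries with any fixed number of patterns, polynomially faster than by a scan.

The result has limits. Our $\delta$ is very small: already for two vectors it is exponentially small in $1/\eps$, so the structure is not practical. Our bounds depend on the number of documents, and for two patterns they do not improve on $\tO(\sqrt{NK})$ when $D$ is close to $N$. It remains open whether $\delta$ can be polynomial in $\eps$, or positive in strictly linear space. We also do not know whether $D$ can be replaced by the number of documents that contain the rarest pattern of a conjunction, or whether ranking by the sum of frequencies can be made exact within the same bounds.

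\end{document}
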